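\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qb}{\breve{\mathbb{Q}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Nm}{\mathrm{Nm}}
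\newcommand{\ord}{\mathrm{ord}}
\newcommand{\BdR}{B_{\mathrm{dR}}}
\newcommand{\wa}{\mathrm{wa}}
\newcommand{\adm}{\mathrm{a}}

\title[Weak admissibility and Newton strata]{On weak admissibility over non-discretely valued fields and Newton strata in rigid families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that ``weakly admissible implies admissible'' holds over every complete extension of $\Qb$ whose value group has no non-zero infinitely $p$-divisible element, and that no weaker condition on the value group suffices. This extends the theorem of Colmez and Fontaine beyond discretely valued fields and gives the mixed characteristic counterpart of a theorem of Hartl. By the same method we prove an identity principle for Newton strata: on a smooth connected rigid space mapping to a $\BdR^+$-Schubert cell, all Abhyankar points lie in one open stratum. We also show that the geometric monodromy group of a $p$-adic period map is determined by the inertia group at any single Abhyankar point.
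\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime and let $\Qb$ be the completed maximal unramified extension of $\Q_p$. Consider a triple $(\G,b,\mu)$, where $\G$ is a connected reductive group over $\Q_p$, $b\in \G(\Qb)$, and $\mu$ is a conjugacy class of minuscule cocharacters with reflex field $E$. The flag variety $\F$ of type $\mu$ over $\breve E=E\Qb$ contains two open analytic subspaces
\[
\F^{\adm}\subset \F^{\wa}\subset \F .
\]
The weakly admissible locus $\F^{\wa}$ of Rapoport and Zink \cite{RZ} is cut out by Fontaine's inequalities on sub-isocrystals, so it is defined by linear algebra. The admissible locus $\F^{\adm}$ is the set of points to which one can attach a Galois representation. For a local Shimura datum it is the image of the period morphism.

The theorem of Colmez and Fontaine \cite{CF} says that $\F^{\adm}(L)=\F^{\wa}(L)$ if $L$ is discretely valued with perfect residue field. By enlarging the residue field one gets the same equality for every discretely valued $L$. On the other hand, Hartl \cite{Har13} and Faltings \cite{Fal} showed that the two spaces differ in general, and for basic $b$ Chen, Fargues and Shen \cite{CFS} determined the triples for which they agree. This leaves the question of the \emph{fields} for which they agree.

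For the analogous period spaces in equal characteristic, Hartl \cite[Theorem 2.5.3]{Har11} proved the equality for a large class of fields. It contains all those whose value group has no non-zero infinitely $p$-divisible element. In mixed characteristic, the proofs of the Colmez--Fontaine theorem in \cite{CF, Ber, Kis, FF} all assume that the valuation is discrete. To our knowledge the question has remained open for non-discrete valuations, even with value group $\Z+\Z\sqrt2$. The first goal of this paper is to answer it. The second is to prove its geometric counterpart, in which $\Qb$ is replaced by an algebraically closed field.

\subsection{Weak admissibility}

Valuations are real valued and normalized by $v(p)=1$. We write $\Gamma_L=v(L^\times)$. The next two results are proved in section \ref{sec:wa}.

\begin{theorem}\label{thm:A}
Let $\Gamma$ be a subgroup of $\R$ containing $\Z$. The following are equivalent.
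\begin{enumerate}
\item For every triple $(\G,b,\mu)$ and every complete extension $L$ of $\breve E$ with $\Gamma_L\subset\Gamma$, we have $\F^{\adm}(L)=\F^{\wa}(L)$.
\item $\bigcap_{n\ge0}p^n\Gamma=0$.
\end{enumerate}
\end{theorem}

There is no hypothesis on the residue field. Condition (2) holds for all finitely generated groups, and also for groups such as $\Z_{(p)}$. Thus the value group of every Berkovich point of $\F^{\wa}\setminus\F^{\adm}$ contains a copy of $\Z[1/p]$.

For fields without defect there is a criterion in terms of the field itself. We call a complete field $L$ \emph{strict} if its residue field is separably closed and $[L':L]=e(L'/L)f(L'/L)$ for every finite extension $L'/L$.

\begin{theorem}\label{thm:B}
Let $L$ be a strict extension of $\Qb$. Then $\F^{\adm}(L)=\F^{\wa}(L)$ for all triples with $\breve E\subset L$ if and only if no element $a\in L^\times$ with $v(a)>0$ has a compatible system of $p$-power roots in $L$.
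\end{theorem}

\begin{remark}
\begin{enumerate}
\item We prove more, and for cocharacters that need not be minuscule: over these fields, the Harder--Narasimhan filtration of a modified bundle always comes from a filtration by sub-isocrystals (theorem \ref{thm:HN}). For classical points this is the comparison of the Newton and Harder--Narasimhan stratifications studied in \cite{Vie}.
\item As a consequence, Tate's full faithfulness theorem and the existence of $p$-divisible groups with prescribed weakly admissible periods hold over $\OO_L$ whenever $\bigcap p^n\Gamma_L=0$ (corollary \ref{cor:pdiv}).
\end{enumerate}
\end{remark}

\subsection{Newton strata in rigid families}

Let $C$ be an algebraically closed complete extension of $\Qb$, and now let $\mu$ be arbitrary. Let $\Gr_{\G,\mu}$ be the Schubert cell of type $\mu$ in the $\BdR^+$-Grassmannian over $C$. If $\mu$ is minuscule, it is the diamond of $\F_C$. Let $Z$ be a smooth connected rigid space over $C$, and let
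\[
g:Z^{\diamond}\longrightarrow \Gr_{\G,\mu}
\]
be a morphism over $C$. For each point $z$ of $Z$ we modify the $\G$-bundle $\E_b$ on the Fargues--Fontaine curve by $g(z)$, and we denote by $\nu(z)$ the Harder--Narasimhan vector of the result.

The function $\nu$ is semicontinuous for the analytic topology \cite{KL}, but its level sets are far from being Zariski constructible. Nevertheless, $\nu$ has a generic value in a strong sense. Recall that $x\in Z$ is an \emph{Abhyankar point} if the transcendence degree of the residue field of $\HH(x)$ over that of $C$, plus the rational rank of $\Gamma_{\HH(x)}/\Gamma_C$, equals $\dim Z$. The next two results are proved in section \ref{sec:rigid}.

\begin{theorem}\label{thm:C}
The function $\nu$ takes the same value $\nu_Z$ at all Abhyankar points of $Z$, and $\nu(z)\ge\nu_Z$ for all $z\in Z$. The set $Z^{\mathrm{gen}}=\{z\mid \nu(z)=\nu_Z\}$ is open and dense. Moreover:
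\begin{enumerate}
\item For every representation $\rho$ of $\G$, the Harder--Narasimhan filtrations at all points of $Z^{\mathrm{gen}}$ are induced by one filtration of the vector bundle $\E_b(\rho)$, defined over $C$.
\item If $Z$ is a curve, then $Z\setminus Z^{\mathrm{gen}}$ consists of $C$-rational points.
\end{enumerate}
\end{theorem}

In particular, if a closed union of Newton strata contains the image of a non-empty open subset of $Z$, then it contains the image of $Z$.

\begin{theorem}\label{thm:D}
Suppose that $\G=\GL_n$ and that the modified bundle is trivial at every point of $Z$. Let $\mathbb L$ be the resulting $\Q_p$-local system. Let $x$ be an Abhyankar point, and let $M\subset\GL(\mathbb L_{\bar x})$ be the Zariski closure of the image of de Jong's fundamental group $\pi_1(Z,\bar x)$. Then the image of every open subgroup of the inertia group of $\HH(x)$ is Zariski dense in $M$. In particular, $M$ is connected and does not change when $Z$ is replaced by a non-empty connected open subspace.
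\end{theorem}

\begin{remark}
\begin{enumerate}
\item Theorem \ref{thm:C} implies that $Z^{\mathrm{gen}}$ is connected when $Z$ is algebraic (corollary \ref{cor:conn}). For $Z=\F_C$ this is the minuscule case of the theorem of Gleason and Louren\c{c}o \cite{GL} on the connectedness of period domains.
\item Monodromy over an entire period domain is studied in \cite{dJ, Chen, GL}, and a $p$-adic analogue of the theory of special subvarieties is developed by Howe and Klevdal \cite{HK}. In theorems \ref{thm:C} and \ref{thm:D}, the element $b$ is arbitrary and $Z$ need not descend to a discretely valued field.
\end{enumerate}
\end{remark}

\subsection{Strategy}

A modification does not change the generic fibre of a vector bundle, so it identifies the subbundles of the two bundles. We transport the Harder--Narasimhan filtration of the modified bundle back to $\E_b$, where it is stable under the Galois group of $L$. This step is taken from the proof of the Colmez--Fontaine theorem in \cite[Chapter 10]{FF}. It remains to classify the Galois-stable subbundles of $\E_b$ when $L$ is not discretely valued.

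The Pl\"ucker vector of such a subbundle transforms by a character with values in $\Z_p^\times$. We show, by extending a theorem of Tate to strict fields, that this character has finite order. The Pl\"ucker coordinates are then invariant periods, and unique factorization on the curve expresses them through elements of the tilt of $L$. In the situation of theorem \ref{thm:A} this tilt is trivially valued, and in that of theorem \ref{thm:C} it equals $C^\flat$. In both cases the subbundle is constant.

\subsubsection*{Organization of the paper}

Section \ref{sec:gen} collects what we need about the Fargues--Fontaine curve. In section \ref{sec:tate} we prove Tate's theorem for strict fields, and in section \ref{sec:stable} we classify Galois-stable subbundles. Section \ref{sec:wa} contains the results on weak admissibility and section \ref{sec:rigid} those on rigid families.

\section*{Notation}

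\begin{itemize}
\item A \emph{complete field} is a complete real valued extension $L$ of $\Qb$. We write $\Omega$ for the completion of an algebraic closure of $L$, and $\Gal_L$ for the absolute Galois group.
\item We use the Ax--Sen--Tate theorem \cite{Ax}, which holds for all such $L$: the invariants in $\Omega$ of a closed subgroup of $\Gal_L$ form the completion of its fixed field.
\item $\Omega^\flat=\varprojlim_{x\mapsto x^p}\Omega$ is the tilt, with valuation $v(u)=v(u^\sharp)$ and maximal ideal $\mathfrak m^\flat$. We put $L^\flat=(\Omega^\flat)^{\Gal_L}=\varprojlim_{x\mapsto x^p}L$. It is a closed perfect subfield of $\Omega^\flat$, possibly trivially valued.
\item Isocrystals are over $\Qb$, and $t_N(D)$ is the sum of the slopes of $D$.
\item Rigid spaces are separated and taut, and their points are Berkovich points. We write $\HH(z)$ for the completed residue field at $z$.
\item A subbundle is a saturated subsheaf of a vector bundle. Harder--Narasimhan polygons are concave.
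\end{itemize}

\section{Generalities on the Fargues--Fontaine curve}\label{sec:gen}

\subsection{Periods and vector bundles}

Let $\Omega$ be an algebraically closed complete field. Let $B=B_\Omega$ be the period ring attached to $\Omega^\flat$ in \cite{FF}. It is a domain containing $\Qb$, with a Frobenius $\varphi$ and a $\Qb$-algebra map $\theta:B\to\Omega$. Put $t=\log[\epsilon]$, where $\epsilon$ is a compatible system of primitive $p$-power roots of unity. The curve is
\[
X=X_\Omega=\mathrm{Proj}\bigoplus_{d\ge0}B^{\varphi=p^d},
\]
and $t$ vanishes at a single closed point $\infty$, with completed local ring $\BdR^+$. An isocrystal $D$ defines a vector bundle $\E(D)$ of degree $-t_N(D)$, and $D\mapsto\E(D)$ is an exact tensor functor.

\begin{theorem}[Fargues--Fontaine {\cite[Chapters 4, 6 and 8]{FF}}]\label{thm:FF}
Let $h\ge1$.
\begin{enumerate}
\item The space $B^{\varphi^h=p^d}$ is zero for $d<0$ and equals $\Q_{p^h}$ for $d=0$. For $d>0$, each of its non-zero elements is a product of $d$ elements of $B^{\varphi^h=p}$, which are unique up to order and up to $\Q_{p^h}^\times$.
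\item The map $u\mapsto\log[u]$ is a topological isomorphism from $1+\mathfrak m^\flat$ to $B^{\varphi=p}$. The kernel of $\theta$ on $B^{\varphi=p}$ is $\Q_pt$.
\item The map $a\mapsto\sum_{n\in\Z}p^n[a^{p^{-hn}}]$ is a bijection from $\mathfrak m^\flat$ to $B^{\varphi^h=p}$.
\item Every vector bundle on $X$ is isomorphic to some $\E(D)$, and $\E(D)$ is semistable if and only if $D$ is isoclinic. We have
\[
\Hom(\OO(e),\E(D))=(D\otimes B)^{\varphi=p^{-e}},
\]
and an element $s$ of this space vanishes at $\infty$ if and only if $\theta(s)=0$ in $D\otimes\Omega$.
\end{enumerate}
\end{theorem}

By (4), a semistable bundle of degree zero is trivial, and Harder--Narasimhan filtrations commute with extensions of $\Omega$.

\subsection{Modifications}

The completion of $\E=\E(D)$ at $\infty$ is $\Lambda_0=D\otimes\BdR^+$. A $\BdR^+$-lattice $\Lambda\subset D\otimes\BdR$ defines a bundle $\E_\Lambda$, which agrees with $\E$ away from $\infty$ and has completion $\Lambda$ at $\infty$. It also defines a decreasing filtration of $D_\Omega=\Lambda_0/t\Lambda_0$ by
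\[
\Fil^i_\Lambda=\text{the image of }t^i\Lambda\cap\Lambda_0 .
\]
Choose a basis $(e_j)$ of $\Lambda_0$ such that $(t^{-a_j}e_j)$ is a basis of $\Lambda$. Then $\Fil^i_\Lambda$ is spanned by the $e_j$ with $a_j\ge i$, and
\begin{equation}\label{eq:deg}
\deg\E_\Lambda=t_H(D)-t_N(D),\qquad t_H(D)=\sum_i i\dim\mathrm{gr}^i=\sum_j a_j .
\end{equation}
For a sub-isocrystal $D'$ we define $t_H(D')$ by means of the induced filtration. The pair $(D,\Fil_\Lambda)$ is \emph{weakly admissible} if $t_H(D')\le t_N(D')$ for all $D'$, with equality for $D'=D$.

Since $\E$ and $\E_\Lambda$ have the same generic fibre, their subbundles correspond bijectively. We write this bijection as $\E'\mapsto\E'_\Lambda$. For $0\neq s\in D\otimes\BdR$ we put $\ord_\Lambda(s)=\max\{m\mid s\in t^m\Lambda\}$.

Let $\E'\subset\E$ be a subbundle of rank $r$ and degree $e$. Then $\det\E'\simeq\OO(e)$ is a line subbundle of $\E(\wedge^rD)$. It is therefore given by an element
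\[
s\in(\wedge^rD\otimes B)^{\varphi=p^{-e}},\qquad \theta(s)\ne0,
\]
which is unique up to $\Q_p^\times$. We call $s$ a \emph{Pl\"ucker vector} of $\E'$.

\begin{lemma}\label{lem:deg}
\begin{enumerate}
\item With this notation, $\deg\E'_\Lambda=e+\ord_{\wedge^r\Lambda}(s)$.
\item For a sub-isocrystal $D'\subset D$ we have $\deg\E(D')_\Lambda\le t_H(D')-t_N(D')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $m=\ord_{\wedge^r\Lambda}(s)$. The line bundle $\det\E'_\Lambda$ agrees with $\det\E'$ away from $\infty$, and at $\infty$ it is generated by $t^{-m}s$. This gives (1).

The bundle $\E(D')_\Lambda$ is the modification of $\E(D')$ by $\Lambda'=\Lambda\cap(D'\otimes\BdR)$. We have $\Fil^i_{\Lambda'}\subset\Fil^i_\Lambda\cap D'_\Omega$ for all $i$, so (2) follows from \eqref{eq:deg} applied to $(D',\Lambda')$.
\end{proof}

We now recall the definition of the two period domains. A representation $\rho$ of $\G$ over $\Q_p$ turns $b$ into an isocrystal $D_\rho$, and $\E_b(\rho)=\E(D_\rho)$. A point $x\in\Gr_{\G,\mu}(\Omega)$ gives a lattice $\Lambda_{x,\rho}\subset D_\rho\otimes\BdR$. We normalize $\Gr_{\G,\mu}$ so that the integers $a_j$ are the weights of $\rho\circ\mu$. The filtrations $\Fil_{\Lambda_{x,\rho}}$ define the Bia{\l}ynicki-Birula morphism from $\Gr_{\G,\mu}$ to the diamond of the flag variety, which is an isomorphism for minuscule $\mu$ \cite[Proposition 19.4.2]{SW20}.

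In the minuscule case, $x$ lies in $\F^{\wa}$ if $(D_\rho,\Fil_{\Lambda_{x,\rho}})$ is weakly admissible for all $\rho$. It lies in $\F^{\adm}$ if $\E(D_\rho)_{\Lambda_{x,\rho}}$ is trivial for all $\rho$. One has $\F^{\adm}\subset\F^{\wa}$; see \cite{Har13, CFS}. These constructions are functorial in $\Omega$. In particular, for $x\in\F(L)$ the lattices $\Lambda_{x,\rho}$ are stable under $\Gal_L$.

\section{An analogue of Tate's theorem}\label{sec:tate}

The following result is due to Tate \cite{Tate} for discretely valued fields with perfect residue field. We follow his method of normalized traces. The ramification estimate that it requires is lemma \ref{lem:tower}, which for discrete valuations goes back to Hyodo \cite{Hyo}.

\begin{theorem}\label{thm:tate}
Let $L$ be strict. Let $\alpha\in\Omega^\times$ satisfy $\sigma(\alpha)=\chi(\sigma)\alpha$ for all $\sigma\in\Gal_L$, where $\chi(\sigma)\in\Q_p^\times$. Then $\chi$ has finite image.
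\end{theorem}

Note that a finite extension of a strict field is strict. For an element $x$ of an extension of a field $K$, we write $d(x,K)=\sup_{a\in K}v(x-a)$. Let $\zeta$ be a primitive $p$-th root of unity.

\begin{lemma}\label{lem:degp}
Let $K$ be strict and contain $\zeta$, and let $N/K$ be cyclic of degree $p$ with generator $\sigma$. There is a real number $i=i(N/K)$, with $0<i\le\frac1{p-1}$, such that the following hold for all $x\in N$.
\begin{enumerate}
\item The supremum $d(x,K)$ is attained, and $v(\sigma x-x)=i+d(x,K)$.
\item $v(\Tr_{N/K}x)\ge v(x)+(p-1)i$.
\item If $v(x)\ge0$, then $v(\Nm_{N/K}(1+x)-1)\ge\min\{p\,v(x),\ v(x)+(p-1)i\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Either $e(N/K)=p$, or the residue extension is purely inseparable of degree $p$. In the first case choose $\pi\in N^\times$ with $v(\pi)\notin\Gamma_K$. In the second choose a unit $\pi$ whose residue generates the residue extension. In both cases
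\[
v\Big(\sum_{k=0}^{p-1}a_k\pi^k\Big)=\min_k v(a_k\pi^k)\qquad(a_k\in K),
\]
and $\sigma$ acts trivially on the residue field. Write $\sigma\pi/\pi=1+c$. This unit has norm $1$, so its residue is a $p$-th root of unity, hence equal to $1$. Thus $i=v(c)$ is positive, and it is finite because $\pi\notin K$.

Let $x=\sum a_k\pi^k$. Then $d(x,K)=v(x-a_0)$, and
\[
\sigma x-x=\sum_{k=1}^{p-1}a_k\pi^k\big((1+c)^k-1\big)=c\sum_{k=1}^{p-1}ka_k\pi^k+y,\qquad v(y)\ge2i+v(x-a_0).
\]
This proves (1). Applying (1) to an element $x\ne0$ with $\sigma x=\zeta x$ gives $i\le v(\zeta-1)=\frac1{p-1}$.

By (1), the operator $\sigma-1$ raises valuations by at least $i$. Since $\Tr_{N/K}\equiv(\sigma-1)^{p-1}$ modulo $p\Z[\sigma]$ and $(p-1)i\le1$, we obtain (2).

The group $\Z/p$ acts freely on the set of its non-empty proper subsets. Expanding the product of the conjugates of $1+x$ therefore gives $\Nm(1+x)=1+\Nm(x)+\Tr(x')$, where $x'$ is a sum of non-empty products of conjugates of $x$. So (3) follows from (2).
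\end{proof}

\begin{lemma}\label{lem:tower}
Let $K$ be strict and contain $\zeta$. Let $M/K$ be cyclic of degree $p^2$, with generator $\gamma$ and intermediate field $N$. Put $i=i(N/K)$ and $j=i(M/N)$, computed with the generators $\gamma$ and $\gamma^p$. Then
\[
j\ \ge\ \min\Big\{\frac1p,\ (p-1)i\Big\}+\frac ip .
\]
\end{lemma}

\begin{proof}
Choose $y\in M^\times$ with $\gamma^py=\zeta y$. Lemma \ref{lem:degp}(1) gives $v(y)+\frac1{p-1}=j+d(y,N)$. If $d(y,N)=v(y)$, then $j=\frac1{p-1}\ge\frac{1+i}{p}$ and we are done. Otherwise we divide $y$ by a best approximation in $N$, and so we may assume that
\[
y=1+x,\qquad 0<v(x)=\frac1{p-1}-j<\frac1{p-1}.
\]

The element $\beta=\gamma(y)/y$ is fixed by $\gamma^p$, so it lies in $N$. We have $\Nm_{N/K}\beta=\gamma^p(y)/y=\zeta$. Write $\beta=1+w$, so that $v(w)>0$. Lemma \ref{lem:degp}(3) gives $\frac1{p-1}\ge\min\{p\,v(w),\,v(w)+(p-1)i\}$, that is,
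\begin{equation}\label{eq:w}
v(w)\le\frac1{p-1}-\min\Big\{\frac1p,\ (p-1)i\Big\}.
\end{equation}

If $0<v(z)<\frac1{p-1}$, then $v((1+z)^p-1)=p\,v(z)$. This applies to $z=x$ and to $z=w$. The unit $y^p$ lies in $N$, so lemma \ref{lem:degp}(1) yields
\[
p\,v(w)=v(\beta^p-1)=v\big(\gamma(y^p)-y^p\big)\ge i+v(y^p-1)=i+p\,v(x).
\]
Hence $j=\frac1{p-1}-v(x)\ge\frac1{p-1}-v(w)+\frac ip$, and we conclude by \eqref{eq:w}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:tate}]
The character $\chi$ is continuous with values in $\Z_p^\times$. Suppose that its image is infinite. After a finite extension of $L$, we may assume that $\zeta\in L$ and that $\chi$ cuts out a $\Z_p$-extension $L_\infty=\bigcup L_n$. Let $\gamma$ be a topological generator of its Galois group. Put $i_n=i(L_{n+1}/L_n)$ and $\varepsilon_n=1-(p-1)i_n\ge0$.

If $(p-1)i_n<1/p$, then lemma \ref{lem:tower} gives $i_{n+1}\ge(p-1+1/p)\,i_n\ge\frac32i_n$. Since $i_0>0$, we have $(p-1)i_n\ge1/p$ for some $n$. For such an $n$ the lemma gives $i_{n+1}\ge(1+i_n)/p$. This means that $\varepsilon_{n+1}\le\varepsilon_n/p$, and it also implies $(p-1)i_{n+1}\ge1/p$. Therefore $\varepsilon=\sum_n\varepsilon_n$ is finite.

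Define $R_n:L_\infty\to L_n$ by $R_n=p^{n-m}\Tr_{L_m/L_n}$ on $L_m$, for $m\ge n$. By lemma \ref{lem:degp}(2), we have $v(R_nx)\ge v(x)-\varepsilon$. So the $R_n$ extend to uniformly bounded $L$-linear operators on $\widehat L_\infty$ that commute with $\gamma$. Moreover $R_nx\to x$ for every $x\in\widehat L_\infty$, because this holds on the dense subspace $L_\infty$.

By Ax--Sen--Tate, $\alpha\in\widehat L_\infty$. Since $\gamma^{p^n}$ fixes $L_n$, we get
\[
R_n\alpha=\gamma^{p^n}R_n\alpha=\chi(\gamma)^{p^n}R_n\alpha .
\]
As $\chi(\gamma)$ has infinite order, $R_n\alpha=0$ for all $n$. Hence $\alpha=0$, a contradiction.
\end{proof}

\section{Galois-stable subbundles}\label{sec:stable}

\subsection{Constancy of stable subbundles}

In this subsection $L$ is a strict field that satisfies one of the following conditions.
\begin{enumerate}
\item[(H1)] The valuation on $L^\flat$ is trivial.
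\item[(H2)] $L$ contains an algebraically closed complete field $C$, and $L^\flat=C^\flat$.
\end{enumerate}
An element of $\Omega^\flat$ that is fixed by an open subgroup of $\Gal_L$ is algebraic over $L^\flat$. Hence each condition passes to finite extensions of $L$. Under (H2) we regard $B_C$ as a subring of $B=B_\Omega$; it contains $t$. The group $\Gal_L$ acts on $D\otimes B$ through the second factor.

\begin{lemma}\label{lem:periods}
Let $f\in B^{\varphi^h=p^d}$ be fixed by an open subgroup of $\Gal_L$. Then $f\in\Q_{p^h}$ under (H1), and $f\in B_C$ under (H2).
\end{lemma}

\begin{proof}
By theorem \ref{thm:FF}(1) we may assume that $f\ne0$ and $d>0$. The element
\[
F=f\cdot\varphi(f)\cdots\varphi^{h-1}(f)
\]
is non-zero and lies in $B^{\varphi=p^d}$. Write $F=F_1\cdots F_d$ with $F_k\in B^{\varphi=p}$. The stabilizer of $f$ permutes the lines $\Q_pF_k$, and the stabilizer of each line is closed. So after a finite extension of $L$, we may assume that $\Gal_L$ fixes $f$ and preserves each of these lines.

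Suppose that $F_k\notin\Q_pt$. Then $\theta(F_k)\neq0$. By theorem \ref{thm:tate} applied to $\theta(F_k)$, an open subgroup of $\Gal_L$ fixes $F_k$. Write $F_k=\log[u]$. This subgroup fixes $u-1$, which is a non-zero element of $\mathfrak m^\flat$. Under (H1) this is impossible. Under (H2) it gives $u\in C^\flat$, and so $F_k\in B_C$.

Assume (H1). We have shown that $F\in\Q_p^\times t^d$. Since $F$ is invariant and $d>0$, the cyclotomic character of $\Gal_L$ has finite image. Then $\epsilon-1$ is a non-zero element of $\mathfrak m^\flat$ with open stabilizer, which is impossible. So the case $f\neq 0$, $d>0$ does not occur.

Assume (H2). We have shown that $F\in B_C$. By theorem \ref{thm:FF}(1) over $C$, the element $F$ is a product of $dh$ elements of $B_C^{\varphi^h=p}$. By uniqueness of the factorization over $\Omega$, its factor $f$ is the product of $d$ of them, up to $\Q_{p^h}^\times$. Hence $f\in B_C$.
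\end{proof}

\begin{proposition}\label{prop:const}
Let $D$ be an isocrystal.
\begin{enumerate}
\item Let $s\in(D\otimes B)^{\varphi=p^m}$ satisfy $\theta(s)\ne0$, and suppose that the line $\Q_ps$ is $\Gal_L$-stable. Then $s\in D$ under (H1), and $s\in D\otimes B_C$ under (H2).
\item Let $\E'$ be a $\Gal_L$-stable subbundle of $\E(D)$ on $X_\Omega$. Under (H1), we have $\E'=\E(D')$ for a sub-isocrystal $D'\subset D$. Under (H2), $\E'$ is the pullback of a subbundle of $\E(D)$ on $X_C$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the Dieudonn\'e--Manin classification, there are an integer $h\ge1$ and a basis $(e_j)$ of $D$ with $\varphi^he_j=p^{c_j}e_j$. Write $s=\sum e_j\otimes s_j$, so that $s_j\in B^{\varphi^h=p^{mh-c_j}}$. Let $\chi$ be the character by which $\Gal_L$ acts on $s$. Some $\theta(s_j)$ is non-zero, so $\chi$ is trivial on an open subgroup by theorem \ref{thm:tate}. Now (1) follows from lemma \ref{lem:periods}.

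Let $\E'$ have rank $r$ and degree $e$, and let $s$ be a Pl\"ucker vector. Then (1) applies to $s$ and the isocrystal $\wedge^rD$. The subbundle $\E'$ is the kernel of
\[
\E(D)\longrightarrow\E(\wedge^{r+1}D)(-e),\qquad y\longmapsto y\wedge s .
\]
Under (H1) this map comes from a morphism of isocrystals, and we take $D'$ to be its kernel. Under (H2) the map is defined over $X_C$, and its kernel commutes with the flat base change $X_\Omega\to X_C$.
\end{proof}

\subsection{Two classes of fields}

\begin{lemma}\label{lem:H1}
Let $L$ be a complete field with $\bigcap_np^n\Gamma_L=0$. Then $L$ is contained in a strict field satisfying (H1).
\end{lemma}

\begin{proof}
Choose a valued extension of $L$ with the same value group and with algebraically closed residue field. Let $L_1$ be a maximal immediate extension of it. A maximal valued field is complete and has no defect, so $L_1$ is strict. For $0\ne u\in L_1^\flat$ and every $n$, we have $v(u)=p^nv\big((u^{1/p^n})^\sharp\big)\in p^n\Gamma_L$. Hence $v(u)=0$.
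\end{proof}

\begin{lemma}\label{lem:H2}
Let $x$ be an Abhyankar point of a smooth connected rigid space over $C$, and let $L$ be the completed maximal unramified extension of $\HH(x)$. Then $L$ is strict and satisfies (H2).
\end{lemma}

\begin{proof}
Let $n$ be the dimension. Choose functions $T_1,\dots,T_n$ near $x$ such that the residues of $T_1,\dots,T_r$ form a transcendence basis of the residue extension, and the values of $T_{r+1},\dots,T_n$ are rationally independent modulo $\Gamma_C$. The valuation on $C(T_1,\dots,T_n)$ is then monomial. Let $K$ be the completion of this field. The fibre through $x$ of the map $(T_1,\dots,T_n)$ has dimension zero, so $\HH(x)$ is finite over $K$. Hence $L$ is finite over the completed maximal unramified extension $L_0$ of $K$, and it suffices to treat $L_0$.

The generalized stability theorem \cite{Kuh} says that a monomial valuation on a rational function field over a defectless field is defectless. So $K$ has no defect, and this property passes to unramified extensions and, by Krasner's lemma, to completions. Thus $L_0$ is strict.

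The field $L_0^\flat$ is a perfectoid extension of $C^\flat$. Its value group is $p$-divisible and contained in $\Gamma_K$. Since $\Gamma_K/\Gamma_C\simeq\Z^{n-r}$, this value group equals $\Gamma_C$.

Let $k$ be the residue field of $C$. The residue field of $L_0^\flat$ is a perfect subfield of $k(T_1,\dots,T_r)^{\mathrm{sep}}$. Consider the minimal polynomial over $k(T_1,\dots,T_r)$ of an element of this subfield. Its coefficients are $p^m$-th powers in the separable closure for all $m$, hence also in $k(T_1,\dots,T_r)$, so they lie in $k$. Thus the residue field of $L_0^\flat$ is $k$.

Let $C_1\subset\Omega$ be the untilt of $L_0^\flat$ over $C$ \cite{Sch}. It is an immediate extension of $C$. It is fixed pointwise by $\Gal_{L_0}$, so it lies in $L_0$. If $z\in C_1\setminus C$, then $d(z,C)$ is not attained, because in an immediate extension every approximation can be improved. So it remains to show that $d(z,C)$ is attained for every $z\in L_0\setminus C$.

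As $C$ is closed, $d(z,C)$ is finite, and we may replace $z$ by any sufficiently close element. So we may assume that $z$ lies in a finite unramified extension of $K$, with orthonormal basis $e_1=1,e_2,\dots,e_m$. We may also assume that the coordinates of $z$ are rational functions with a common denominator $Q$. Then $1$ and $z$ lie in the $C$-span of finitely many of the elements $T^Ie_j/Q$, which form an orthogonal family. Choose a coordinate in this family at which the vector $1$ attains its valuation. Let $c\in C$ be such that this coordinate of $z-c$ vanishes. For all $c'\in C$ we then have $v(z-c')=\min\{v(z-c),v(c-c')\}$. Hence $c$ is a best approximation.
\end{proof}

\section{Weakly admissible implies admissible}\label{sec:wa}

\subsection{The Harder--Narasimhan filtration}

\begin{theorem}\label{thm:HN}
Let $L$ be a complete field. Assume that $\bigcap_np^n\Gamma_L=0$, or that $L$ is strict and satisfies (H1). Let $D$ be an isocrystal and let $\Lambda\subset D\otimes\BdR$ be a $\Gal_L$-stable lattice. Then every step of the Harder--Narasimhan filtration of $\E(D)_\Lambda$ has the form $\E(D')_\Lambda$ for a sub-isocrystal $D'\subset D$. If $(D,\Fil_\Lambda)$ is weakly admissible, then $\E(D)_\Lambda$ is trivial.
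\end{theorem}

\begin{proof}
Both assertions can be checked after an extension of $L$. So by lemma \ref{lem:H1} we may assume that $L$ is strict and satisfies (H1).

The group $\Gal_L$ acts on $\E(D)_\Lambda$ and preserves its Harder--Narasimhan filtration, by uniqueness. The corresponding subbundles of $\E(D)$ are therefore $\Gal_L$-stable. By proposition \ref{prop:const}, they come from sub-isocrystals.

If $(D,\Fil_\Lambda)$ is weakly admissible, then $\E(D)_\Lambda$ has degree $0$ by \eqref{eq:deg}. By lemma \ref{lem:deg}(2), the first step of its Harder--Narasimhan filtration has degree at most $0$. So $\E(D)_\Lambda$ is semistable, and hence trivial.
\end{proof}

For the converse we show that Hartl's example for $\GL_5$ \cite{Har13} exists over every field whose tilt is non-trivially valued.

\begin{proposition}\label{prop:ex}
Let $L$ be a complete field such that the valuation on $L^\flat$ is non-trivial. Let $\G=\GL_5$, let $\mu=(1,1,0,0,0)$, and let $b$ define the simple isocrystal $D$ of slope $2/5$. Then $\F^{\adm}(L)\neq\F^{\wa}(L)$.
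\end{proposition}

\begin{proof}
A point of $\F(L)$ is a plane $\Fil^1\subset D_L$. Since $D$ is simple and $t_N(D)=2$, every such point is weakly admissible.

Let $D'$ be the simple isocrystal of slope $1/2$. Then $H=\Hom(D',D)$ is simple of slope $-1/10$. Choose $0\ne w\in H$ with $\varphi^{10}w=p^{-1}w$, so that $w,\varphi w,\dots,\varphi^9w$ is a basis of $H$. Choose $0\neq a\in L^\flat\cap\mathfrak m^\flat$, and put
\[
y=\sum_{n\in\Z}p^n[a^{p^{-10n}}]\in B^{\varphi^{10}=p},\qquad f=\sum_{k=0}^9\varphi^k(w\otimes y)\in(H\otimes B)^{\varphi=1}.
\]
By theorem \ref{thm:FF}(3), $f$ is a non-zero morphism $\E(D')\to\E(D)$. It is $\Gal_L$-invariant, so $\theta(f)$ is a linear map $D'_L\to D_L$. Let $\Fil^1\subset D_L$ be a plane containing its image. The associated lattice is
\[
\Lambda=\{z\in t^{-1}\Lambda_0\mid\theta(tz)\in\Fil^1_\Omega\},
\]
and it contains $f(t^{-1}D'\otimes\BdR^+)$. So $f$ extends to a non-zero morphism $\E(D')(\infty)\to\E(D)_\Lambda$. The source is semistable of slope $-\frac12+1>0$. Hence $\E(D)_\Lambda$ is not trivial.
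\end{proof}

\begin{proof}[Proof of theorems \ref{thm:A} and \ref{thm:B}]
The condition in theorem \ref{thm:B} is (H1). Under this condition, or under condition (2) of theorem \ref{thm:A}, we apply theorem \ref{thm:HN} to $(D_\rho,\Lambda_{x,\rho})$ for all $\rho$. This gives $\F^{\wa}(L)\subset\F^{\adm}(L)$.

The converse in theorem \ref{thm:B} is proposition \ref{prop:ex}. For the converse in theorem \ref{thm:A}, let $0<\delta\in\bigcap_np^n\Gamma$. If $\delta$ is rational, then $\Z[1/p]\subset\Gamma$, and we take $L$ to be the completion of $\Qb(p^{1/p^\infty})$. If $\delta$ is irrational, we take $L$ to be the completion of $\Qb(T^{1/p^\infty})$ for the monomial valuation with $v(T)=\delta$. In both cases $\Gamma_L\subset\Gamma$ and proposition \ref{prop:ex} applies.
\end{proof}

\subsection{Application to $p$-divisible groups}

\begin{corollary}\label{cor:pdiv}
Let $L$ be a complete field with $\bigcap_np^n\Gamma_L=0$.
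\begin{enumerate}
\item For $p$-divisible groups $H$ and $H'$ over $\OO_L$, we have $\Hom(H,H')=\Hom_{\Gal_L}(T_pH,T_pH')$.
\item Let $\mathcal M$ be the Rapoport--Zink space of a $p$-divisible group over $\overline{\mathbb F}_p$. The period map $\mathcal M(\OO_L)\to\F^{\wa}(L)$ is surjective.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $L_1\supset L$ be as in lemma \ref{lem:H1}. By (H1), the cyclotomic character of $\Gal_{L_1}$ has infinite image. Theorem \ref{thm:tate} for $L_1$ then implies $\Omega(-1)^{\Gal_L}=0$. For an equivariant map $T_pH\to T_pH'$, the composite
\[
\mathrm{Lie}\,H\otimes\Omega(1)\longrightarrow T_pH\otimes\Omega\longrightarrow T_pH'\otimes\Omega\longrightarrow\omega_{H'^\vee}\otimes\Omega
\]
is therefore zero. In other words, the map respects the Hodge--Tate filtrations. By \cite[Theorem B]{SW13}, the functor sending a $p$-divisible group over $\OO_\Omega$ to its Tate module with this filtration is fully faithful. So the map comes from a morphism over $\OO_\Omega$. On each finite level, the matrix of the corresponding map of Hopf algebras has entries in $L\cap\OO_\Omega=\OO_L$. This proves (1).

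Let $x\in\F^{\wa}(L)$. By theorem \ref{thm:A}, $x$ is admissible. The geometric fibre of the period map over an admissible point is the set of $\Z_p$-lattices in the associated Galois representation \cite[\S6]{SW13}. The compact group $\Gal_L$ preserves some lattice. This gives an $L$-point of the generic fibre of $\mathcal M$, that is, a point of $\mathcal M(\OO_L)$ above $x$.
\end{proof}

\section{Newton strata in rigid families}\label{sec:rigid}

In this section $Z$ is a smooth connected rigid space over $C$. By a \emph{family of lattices} in an isocrystal $D$ of dimension $n$, we mean a morphism from $Z^\diamond$ to a Schubert cell for $\GL_n$. It gives a $\BdR^+(R)$-lattice $\Lambda$ in $D\otimes\BdR(R)$ for every affinoid perfectoid $\mathrm{Spa}(R,R^+)$ over $Z$. We write $\Lambda_z$ for its value at a geometric point above $z\in Z$. Direct sums, duals, tensor products and exterior powers of such families are again families of lattices.

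\subsection{The identity principle}

\begin{lemma}\label{lem:ord}
Let $\Lambda$ be a family of lattices in $D$, and let $0\ne s\in D\otimes\BdR(C)$. Put $m=\min_{z\in Z}\ord_{\Lambda_z}(s)$. Then $s$ is a global section of $t^m\Lambda$, and $\ord_{\Lambda_x}(s)=m$ at every Abhyankar point $x$.
\end{lemma}

\begin{proof}
Since $\Lambda\supset t^N\Lambda_0$ for some $N$, the minimum exists, and we may assume that $m=0$. For the same reason $s$ is a section of $t^{-k}\Lambda$ for some $k$. If $k>0$, then the image of $s$ in the finite projective $R$-module $t^{-k}\Lambda/t^{1-k}\Lambda$ vanishes at all geometric points. As $R$ is perfectoid, this image is zero. By descending induction, $s$ is a section of $\Lambda$. Its image $\bar s$ in $\Lambda/t\Lambda$ is not identically zero, because $m=0$.

Let $W_i\subset\Lambda/t\Lambda$ be the image of $\Lambda\cap t^{-i}\Lambda_0$. Locally for the $v$-topology there is a basis $(e_j)$ of $\Lambda_0$ such that $(t^{-a_j}e_j)$ is a basis of $\Lambda$. In these terms $W_i$ is spanned by the $t^{-a_j}e_j$ with $a_j\le i$. So $(W_i)$ is a finite increasing filtration by direct summands, compatible with base change, and multiplication by $t^i$ gives an isomorphism
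\[
W_i/W_{i-1}\simeq\Fil^i_\Lambda/\Fil^{i+1}_\Lambda .
\]

The diamond functor is fully faithful on smooth rigid spaces over $C$ \cite[Proposition 10.2.3]{SW20}. Hence $\Fil_\Lambda$ comes from an analytic map from $Z$ to a flag variety. The right-hand side above is thus an analytic vector bundle on $Z$, and its sections over $Z^\diamond$ are analytic.

Let $i$ be minimal such that $\bar s$ is a section of $W_i$. The image of $\bar s$ in $W_i/W_{i-1}$ is a non-zero analytic section. Its zero locus has dimension less than $\dim Z$, and so it contains no Abhyankar point of $Z$. Therefore $\bar s(x)\ne0$, which means that $\ord_{\Lambda_x}(s)=0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:C}]
\textit{Step 1: vector bundles.} Fix a representation $\rho$. Put $\E=\E(D_\rho)$, and let $\Lambda$ be the family of lattices defined by $g$ and $\rho$. Let $P_z$ be the Harder--Narasimhan polygon of $\E_{\Lambda_z}$. By \eqref{eq:deg}, its endpoint does not depend on $z$.

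Let $x$ be an Abhyankar point and let $L$ be as in lemma \ref{lem:H2}. The lattice $\Lambda_x$ is $\Gal_L$-stable, and so is the Harder--Narasimhan filtration of $\E_{\Lambda_x}$. By proposition \ref{prop:const}, this filtration is induced by subbundles
\[
0=\E^0\subset\E^1\subset\dots\subset\E^l=\E
\]
on $X_C$. Let $r_k$ be the rank of $\E^k$. We apply lemma \ref{lem:ord} to a Pl\"ucker vector of $\E^k$ and to the family $\wedge^{r_k}\Lambda$. Together with lemma \ref{lem:deg}(1), this gives for every $z\in Z$
\begin{equation}\label{eq:poly}
P_z(r_k)\ \ge\ \deg\E^k_{\Lambda_z}\ \ge\ \deg\E^k_{\Lambda_x}\ =\ P_x(r_k).
\end{equation}
The polygon $P_z$ is concave and $P_x$ is linear between consecutive $r_k$. Hence $P_z\ge P_x$.

If $P_z=P_x$, then equality holds in \eqref{eq:poly}. A subbundle whose rank and degree form a vertex of the Harder--Narasimhan polygon is a step of the Harder--Narasimhan filtration. So in this case $(\E^k_{\Lambda_z})_k$ is the Harder--Narasimhan filtration at $z$.

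\smallskip
\textit{Step 2: $\G$-bundles.} The order on Harder--Narasimhan vectors can be tested on the polygons of all representations \cite[Lemma 2.2]{RR}. So step 1 shows that $\nu(z)\ge\nu(x)$ for every $z$ and every Abhyankar point $x$. In particular $\nu$ takes a single value $\nu_Z$ on the Abhyankar points.

The set $Z^{\mathrm{gen}}=\{z\mid\nu(z)\le\nu_Z\}$ is open by semicontinuity \cite[Theorem 7.4.5]{KL}, \cite[\S22.5]{SW20}. It is dense because the Abhyankar points are dense. Assertion (1) was proved at the end of step 1.

\smallskip
\textit{Step 3: curves.} If $Z$ is a curve, then its points of types $2$ and $3$ are Abhyankar points. A point $z$ of type $4$ lies in a disc, and it is given by a nested sequence of closed discs whose radii tend to a positive limit. Let $C'$ be a spherically complete algebraically closed extension of $C$. Over $C'$ these discs intersect in a disc of positive radius, whose maximal point is an Abhyankar point of $Z_{C'}$ above $z$. Since $Z_{C'}$ is connected and maps onto $Z$, step 2 for $Z_{C'}$ shows that $\nu(z)$ is the minimum of $\nu$. This proves (2).
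\end{proof}

\begin{corollary}\label{cor:conn}
If $Z$ is the analytification of a smooth connected quasi-projective variety, then $Z^{\mathrm{gen}}$ is connected.
\end{corollary}

\begin{proof}
Every connected component of the open set $Z^{\mathrm{gen}}$ contains a $C$-point. Two $C$-points $z_1,z_2$ of $Z^{\mathrm{gen}}$ lie in the image of a smooth connected algebraic curve $Y$. The minimum of $\nu$ on $Y$ is then $\nu_Z$. Join preimages of $z_1$ and $z_2$ by an arc in the Berkovich space of $Y$. No interior point of this arc is $C$-rational. So by theorem \ref{thm:C}(2), the image of the arc lies in $Z^{\mathrm{gen}}$.
\end{proof}

\subsection{Monodromy}

\begin{proof}[Proof of theorem \ref{thm:D}]
Let $(D,\Lambda)$ be the isocrystal and the family of lattices attached to the standard representation. The local system $\mathbb L$ is the sheaf of global sections of the modified bundle on the relative curve \cite{KL}. Its stalk at $\bar x$ is
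\[
V=(D\otimes B_\Omega[1/t])^{\varphi=1}\cap\Lambda_x ,
\]
and this construction is compatible with direct sums, duals and tensor products.

An open subgroup of the inertia group of $\HH(x)$ is of the form $\Gal_L$, where $L$ is strict and satisfies (H2) by lemma \ref{lem:H2}. Let $M'\subset M$ be the Zariski closure of its image. By Chevalley's theorem, $M'$ is the stabilizer in $\GL(V)$ of a line $\Q_pw$ in a finite direct sum of spaces $V^{\otimes i}\otimes(V^\vee)^{\otimes j}$. Let $D_1$, $\Lambda_1$ and $\mathbb L_1$ be obtained from $D$, $\Lambda$ and $\mathbb L$ by the same operations.

We view $w$ as a section of $\E(D_1)$ away from $\infty$. Removing its zero or pole at $\infty$, we write $w=t^{-m}s$, where $s\in(D_1\otimes B_\Omega)^{\varphi=p^m}$ and $\theta(s)\ne0$. As $\Gal_L$ fixes $t$, it preserves the line $\Q_ps$. Proposition \ref{prop:const}(1) gives $w\in D_1\otimes B_C[1/t]$.

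Since $w\in\Lambda_{1,x}$, lemma \ref{lem:ord} shows that $w$ is a section of $\Lambda_1$ on all of $Z$. Thus $w$ is a global section of $\mathbb L_1$, and so it is fixed by $M$. Hence $M=M'$.

Some open subgroup of the inertia group maps into the identity component of $M$, so $M$ is connected. The last assertion holds because every non-empty open subspace of $Z$ contains an Abhyankar point.
\end{proof}

\subsection{Scope of generalization}

\subsubsection{Other families of bundles}

In theorem \ref{thm:C} it is essential that the bundles are modifications of one fixed bundle. On the good reduction locus of a modular curve, the Dieudonn\'e module of the universal elliptic curve defines a family of rank two bundles. This family is semistable on the supersingular residue discs and unstable on the ordinary locus, and both sets contain Abhyankar points.

\subsubsection{Fields with defect}

Proposition \ref{prop:ex} gives a necessary condition for every complete field, and theorem \ref{thm:HN} applies to every subfield of a strict field satisfying (H1). There remain fields with defect whose tilt is trivially valued although their value group contains a copy of $\Z[1/p]$. We do not know a criterion for these fields, since lemma \ref{lem:degp} fails for extensions with defect.

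\end{document}
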